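\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\BB}{\mathcal B}
\newcommand{\UU}{\mathcal U}
\newcommand{\XX}{\mathcal X}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\les}{\lesssim}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Universality of the free boundary]{A universality result for the incompressible free boundary Euler equation with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

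\begin{abstract}
We study the two-dimensional Euler equations for a drop with surface tension and no external force. We prove that every smooth motion of a simply connected drop which preserves the area and moves the centroid with constant velocity is approximated, in any $C^k$ norm and on any bounded time interval, by the free boundary of a $C^\infty$ solution. Both conditions are necessary. The vorticity may be confined to an arbitrarily small disk that follows a prescribed path.
\end{abstract}

\maketitle

\section{Introduction}\label{sec01}

A drop of an ideal incompressible liquid occupying a bounded region $\Omega(t)\subseteq\R^2$ evolves according to
\begin{align}
 &u_t+(u\cdot\nabla)u+\nabla p=0 &&\text{in }\Omega(t),\label{E1}\\
 &\operatorname{div}u=0 &&\text{in }\Omega(t),\label{E2}\\
 &p=\sigma\kappa &&\text{on }\partial\Omega(t),\label{E3}\\
 &V=u\cdot N &&\text{on }\partial\Omega(t).\label{E4}
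\end{align}
Here $u$ is the velocity, $p$ is the pressure, and $\sigma>0$ is the surface tension. The symbols $\kappa$, $N$, and $V$ stand for the curvature, the outer unit normal, and the normal speed of the boundary. The conservation of mass and momentum imposes two restrictions on $\Omega(t)$: its area is constant, and its centroid moves with constant velocity. The purpose of this paper is to show that, up to an arbitrarily small error, there are no others.

For rotational flows with $\sigma>0$, local existence was proven by Schweizer \cite{Sw}, Coutand and Shkoller \cite{CS}, and Shatah and Zeng \cite{SZ1,SZ2}. Disconzi, Kukavica, and Tuffaha \cite{DKT} obtained a~priori estimates in three dimensions for velocities in $H^{2.5+\delta}$ with additional regularity on the boundary. We refer to \cite{ABZ} for irrotational flows and to \cite{IPTT} for the sharp theory when $\sigma=0$. These results control the surface for a short time in terms of the velocity in the interior, and they leave open what the interior can make the surface do.

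Beyond the local theory, the known solutions exhibit particular types of behavior. The boundary may touch itself \cite{CCFGG,CS2}, a cavity may collapse \cite{LY}, and the gradient of the vorticity may grow at a double exponential rate \cite{HLY,Tu}. Invariant manifolds near equilibria were constructed in \cite{SZ3}, and the regime of large surface tension was studied in \cite{DE}.

Results in which the motion is prescribed have required an additional source of freedom. Alazard, Baldi, and Han-Kwan \cite{ABH} control small capillary waves by an exterior pressure. Glass and Horsin \cite{GH} prescribe, approximately, the displacement of a curve of fluid particles by injecting fluid through a fixed wall. Dorsz and Glass \cite{DG} control a system of point vortices by means of one vortex which is moved from outside. Convex integration \cite{DS,EPP} gives great flexibility without forcing, but only for weak solutions. For $\sigma=0$, Liu, Pego, and Slep\v{c}ev \cite{LPS} connect two shapes approximately by breaking the fluid into countably many droplets. Finally, the universality theorems for smooth Euler flows in \cite{Ta,To} rely on the choice of a Riemannian manifold of high dimension.

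Here we prove a universality theorem for smooth solutions of \eqref{E1}--\eqref{E4}, for a single drop in the plane and without any force. To our knowledge, it is the first of this kind. The prescribed motion need not be close to an equilibrium, and the time interval and $\sigma>0$ are arbitrary. The whole motion is encoded in the initial velocity. In particular, any shape can be held nearly unchanged for as long as we wish, and any shape can be turned approximately into any other of the same area.

The first obstacle is on the boundary, where the tangential acceleration of a particle is $-\sigma\partial_s\kappa$. If the moving curve is prescribed, the particles behave like beads on a wire, and in general they collide. We prevent this by a fast vibration of small amplitude, whose averaged effect cancels the potential felt by the beads, as for Kapitza's pendulum. We thus get an exact solution near the boundary, with singularities inside. Using Runge's theorem, as in \cite{GH}, we replace the singularities by the field of finitely many point vortices $x_j$, with circulations $\Gamma_j$, arranged in a small wheel.

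These vortices do not move freely, and the main difficulty is to supply the forces they need. We arrange that they satisfy
\begin{equation}\label{E5}
 \Gamma_j\dot x_j=\frac{i}{2\pi}\sum_{k\ne j}\frac{\Gamma_j\Gamma_k+\Lambda_{jk}(t)}{\bar x_j-\bar x_k}+\Gamma_j\overline{g(x_j)},
 \qquad \Lambda_{jk}=\Lambda_{kj}>0,\qquad\sum_{j<k}\Lambda_{jk}=\gamma^2,
\end{equation}
where $\bar g$ is the regular part of the velocity. The free motion corresponds to $\Lambda=0$, and we achieve the positivity of $\Lambda$ by spinning the wheel rapidly. Now add two vortices of circulations $\pm\gamma$ at a very small distance from each other. They travel together at a high speed, and a close encounter with $x_j$ can deflect them in any direction. By the intermediate value theorem, a suitable initial direction makes the pair visit the vortices $x_j$ in any given order. If it spends the fraction $\Lambda_{jk}/\gamma^2$ of its time between $x_j$ and $x_k$, then the momentum it carries produces exactly the additional term in \eqref{E5}. In the last step, we replace all point vortices by smooth ones.

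The idea of steering slow variables by choosing the itinerary of a fast chaotic subsystem appears in the works of Gelfreich and Turaev \cite{GT} and Br\"annstr\"om and Gelfreich \cite{BG}. A fast body shuttling between slower ones is familiar from celestial mechanics \cite{X}. The three vortex problem is classical \cite{A}, and the passage to smooth vortices follows Marchioro and Pulvirenti \cite{MP}.

The main theorem is stated in Section~\ref{sec02}, and the vibrating boundary is constructed in Section~\ref{sec03}. Sections~\ref{sec04} and~\ref{sec05} contain estimates for the free boundary which do not involve any Sobolev norm of the vorticity. The wheel is built in Section~\ref{sec06}, the pair is studied in Sections~\ref{sec07} and~\ref{sec08}, and the proof is completed in Section~\ref{sec09}. In Section~\ref{sec10}, we show that the theorem fails for $\sigma=0$ under the Rayleigh--Taylor condition.

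\section{The boundary variables and the main statement}\label{sec02}

We identify $\R^2$ with $\C$ and write $z\cdot z'=\re(\bar zz')$ and $\T=\R/2\pi\mathbb Z$. A \emph{motion} is a map $X\in C^\infty([0,T]\times\T;\C)$ such that each $X(t,\cdot)$ is a positively oriented embedding. It is \emph{admissible} if the enclosed domain $\Omega_X(t)$ has constant area and its centroid is an affine function of $t$. The boundary of a smooth, simply connected solution of \eqref{E1}--\eqref{E4} is an admissible motion, since
\[
 \frac{d^2}{dt^2}\int_{\Omega(t)}z=-\int_{\Omega(t)}\nabla p=-\sigma\int_{\partial\Omega(t)}\kappa N=0 .
\]
Our main result is an approximate converse.

\begin{Theorem}\label{T01}
Let $\sigma>0$ and $T>0$. Assume that $X$ is an admissible motion on $[0,T]$ and that $c$ is a smooth path with $c(t)\in\Omega_X(t)$. Then for every $k\in\mathbb N$ and $\epsilon>0$ there exist a $C^\infty$ solution $(\Omega,u,p)$ of \eqref{E1}--\eqref{E4} on $[0,T]$ and a motion $\tilde X$ parametrizing $\partial\Omega(t)$ such that
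\begin{equation}\label{E6}
 \Vert\tilde X(t)-X(t)\Vert_{C^k(\T)}<\epsilon
 \qquad\text{and}\qquad
 \operatorname{supp}\operatorname{curl}u(t)\subseteq B(c(t),\epsilon)
\end{equation}
for all $t\in[0,T]$.
\end{Theorem}

Thus a motion is a limit of free boundaries of smooth solutions if and only if it is admissible. The theorem does not assert that the velocity of the boundary converges, and it gives no bound on the energy as $\epsilon\to0$.

Both $X$ and $c$ extend smoothly past $T$, and a time-dependent dilation and translation restore admissibility. We therefore assume that they are given on $[0,T_1]$, where $T_1>T$.

We use the local existence theory \cite{CS,SZ1,SZ2} in the following form. A smooth bounded domain and a smooth divergence-free velocity give rise to a unique smooth solution for a short time. It continues past a finite time provided that the boundary stays uniformly embedded and that the boundary and the velocity stay bounded in every $C^k$.

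Consider a smooth solution whose vorticity $\omega$ has compact support in $\Omega(t)$ and integral zero. Then $\bar u=F+g$, where $g$ is holomorphic in $\Omega(t)$ and
\begin{equation}\label{E7}
 F(t,z)=\frac1{2\pi i}\int\frac{\omega(t,z')}{z-z'}\,dA(z').
\end{equation}
Let $Z(t,\alpha)$ parametrize the boundary, and put $U=u(t,Z)$. There is a real function $b$ such that, with $D_t=\partial_t+b\partial_\alpha$,
\begin{align}
 &D_tZ=U,\qquad D_tU\cdot Z_\alpha=-\sigma\kappa_\alpha,\label{B1}\\
 &\bar U-F(t,Z)\text{ is the trace of a function $g(t,\cdot)$ holomorphic in $\Omega(t)$}.\label{B2}
\end{align}
The second equation in \eqref{B1} may also be written as
\begin{equation}\label{B3}
 \partial_t(U\cdot Z_\alpha)+\partial_\alpha\bigl(b\,U\cdot Z_\alpha\bigr)=\partial_\alpha\bigl(\tfrac12|U|^2-\sigma\kappa\bigr).
\end{equation}
The system \eqref{B1}--\eqref{B2} is invariant under reparametrization. It makes sense for any $F$ which is holomorphic in a neighborhood of $\C\setminus\Omega(t)$ and is $O(z^{-2})$ at infinity, as all the fields $F$ below are. By Cauchy's formula,
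\begin{equation}\label{E8}
 g(t,z)=\frac1{2\pi i}\oint\frac{\bar U\,dZ}{Z-z}.
\end{equation}
The \emph{point vortex system} consists of \eqref{B1}--\eqref{B2} and
\begin{equation}\label{PV}
 F=\frac1{2\pi i}\sum_l\frac{\Gamma_l}{z-z_l},\qquad
 \dot z_l=\frac i{2\pi}\sum_{l'\ne l}\frac{\Gamma_{l'}}{\bar z_l-\bar z_{l'}}+\overline{g(z_l)},\qquad\sum_l\Gamma_l=0 .
\end{equation}
For a smooth function $\phi$, the usual symmetrization \cite{Sc} gives
\begin{equation}\label{W}
 \frac d{dt}\sum_l\Gamma_l\phi(z_l)=\sum_l\Gamma_l\nabla\phi(z_l)\cdot\overline{g(z_l)}+\sum_{l<l'}\Gamma_l\Gamma_{l'}\KK_\phi(z_l,z_{l'}),
\end{equation}
where
\[
 \KK_\phi(z,z')=\frac{(\nabla\phi(z)-\nabla\phi(z'))\cdot i(z-z')}{2\pi|z-z'|^2}
\]
is bounded. The same identity holds for a smooth vorticity, with integrals in place of sums.

\section{A preliminary construction}\label{sec03}

In the first lemma we solve the boundary equations, with a field $F$ of our choice.

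\begin{Lemma}\label{L01}
For every $k$ and $\epsilon$, there is a smooth solution $(Z_*,U_*,F_*)$ of \eqref{B1}--\eqref{B2} on $[0,T_1]$, with the domain $\Omega_*(t)$, which has the following properties.\\
(i) Some parametrization of $\partial\Omega_*(t)$ is within $\epsilon/2$ of $X(t)$ in $C^k$, and $c(t)\in\Omega_*(t)$.\\
(ii) For some $r>0$, the function $F_*$ is smooth in $(t,z)$ and holomorphic in $z$ where $\dist(z,\C\setminus\Omega_*(t))<2r$.\\
(iii) The moment $M_*=\oint zF_*\,dz$ satisfies $\dot M_*=\frac12\oint U_*^2\,d\bar Z_*$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L01}]
Truncating the Fourier series and then dilating and translating, we may assume that $X$ is a trigonometric polynomial in $\alpha$.

For a motion $Y$, let $J=|Y_\alpha|$, and let $W$ and $V$ be the tangential and normal components of $Y_t$. A particle $Z(t)=Y(t,\alpha(t))$ satisfies $\ddot Z\cdot Y_\alpha=-\sigma\kappa_\alpha$ exactly when $\alpha(t)$ solves the Euler--Lagrange equation for $\frac12|\dot Z|^2-\sigma\kappa$. The corresponding momentum is $\mathsf p=\dot Z\cdot Y_\alpha$, and the Hamiltonian is
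\begin{equation}\label{E9}
 \mathcal H_Y(t,\alpha,\mathsf p)=\frac{\mathsf p^2}{2J^2}-\frac{W\mathsf p}{J}-\frac{V^2}2+\sigma\kappa .
\end{equation}
Let $\alpha(t,\beta)$ be the solution with the data $(\alpha,\mathsf p)=(\beta,0)$. We look for an admissible $Y$ close to $X$ for which $\alpha(t,\cdot)$ is a diffeomorphism of $\T$ for all $t\le T_1$.

Choose a constant $C_1$ so large that $B_0=2(C_1+\sigma\kappa_X-V_X^2/2)^{1/2}$ is positive. Let $B$ be the function $B_0e^{in\alpha}$ minus its orthogonal projection in $L^2(J_X\,d\alpha)$ onto the span of $1$, $\re X$, and $\im X$. The coefficients of this projection decay faster than any power of $n$, so $|B|^2\to B_0^2$ in $C^2$ as $n\to\infty$, uniformly in $t$. For $\lambda$ large, consider the motion
\[
 X+\lambda^{-1}\im(Be^{i\lambda t})N_X .
\]
By the orthogonality, its area and centroid differ from those of $X$ by $O(\lambda^{-2})$, and the time derivatives of the differences are $O(\lambda^{-1})$. Let $Y$ be obtained from it by the dilation and the translation which remove these differences. Then $Y$ is admissible, and for fixed $n$ we have
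\[
 Y=X+O(\lambda^{-1}),\qquad Y_t=X_t+\re(Be^{i\lambda t})N_X+O(\lambda^{-1})
\]
in every $C^j(\T)$. Hence, up to $O(\lambda^{-1})$, the function $\mathcal H_Y$ is a trigonometric polynomial in $\lambda t$ with the mean value $\mathcal H_X-|B|^2/4$.

We apply the first order averaging theorem \cite{SVM} to Hamilton's equations together with their variational equations. As $\lambda\to\infty$, the functions $\alpha(t,\cdot)$ converge in $C^1$ to those for $\mathcal H_X-|B|^2/4$, provided that the latter exist on $[0,T_1]$. As $n\to\infty$, this Hamiltonian converges locally in $C^2$ to
\[
 \mathcal H_X-\frac{B_0^2}4=\frac{\mathsf p^2}{2J_X^2}-\frac{W_X\mathsf p}{J_X}-C_1 .
\]
For the last Hamiltonian we have $\mathsf p\equiv0$ and $\dot\alpha=-W_X/J_X$, which generates diffeomorphisms. It therefore suffices to take $n$ large and then $\lambda$ large.

Now $Z_*(t,\beta)=Y(t,\alpha(t,\beta))$ and $U_*=\partial_tZ_*$ satisfy \eqref{B1} with $b=0$, and (i) holds. All the functions above are smooth in $t$ and holomorphic in a fixed strip in the angular variable. Thus $\bar U_*$ is the trace of a function which is holomorphic in a fixed tubular neighborhood of $\partial\Omega_*(t)$. Define
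\[
 F_*(t,z)=\frac1{2\pi i}\oint\frac{\bar U_*\,dZ_*}{z-Z_*}
\]
outside $\Omega_*(t)$. Moving the contour inward gives (ii), and Cauchy's formula in the neighborhood gives \eqref{B2}.

Dropping the asterisks, we have $\bar U\,dZ=U\cdot Z_\beta\,d\beta+i\,U\cdot N\,ds$. The integral of the first term is conserved by \eqref{B3} and vanishes initially. The integral of the second vanishes since the area is constant. Hence $F_*=O(z^{-2})$. Finally,
\[
 M_*=\oint Z\bar U\,dZ=\int_\T Z\,(U\cdot Z_\beta)\,d\beta+i\frac d{dt}\int_{\Omega_*(t)}z ,
\]
where the last term is constant by admissibility. Using \eqref{B3} and $\oint\kappa\,dZ=0$, we get
\[
 \dot M_*=\int_\T\Bigl(U\,(U\cdot Z_\beta)-\frac12|U|^2Z_\beta\Bigr)d\beta=\frac12\oint U^2\,d\bar Z,
\]
which is (iii).
\end{proof}

The solution from Lemma~\ref{L01} is fixed from here on, and all constants may depend on it. We decrease $r$ so that $\dist(c(t),\partial\Omega_*(t))\ge4r$ and so that the inner parallel curves at distance at most $2r$ are embedded. Set
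\[
 \UU(t)=\{z:\dist(z,\C\setminus\Omega_*(t))<r\},\qquad\Vert F\Vert=\sup_{\UU(t)}|F(t,\cdot)| .
\]

\begin{Lemma}\label{L02}
For every $\epsilon'>0$, there exist $K\ge2$ and smooth functions $M_2,\dots,M_K$ of $t$ such that
\[
 F^K=\frac1{2\pi i}\Bigl(\frac{M_*}{(z-c)^2}+\sum_{k=2}^K\frac{M_k}{(z-c)^{k+1}}\Bigr)
\]
satisfies $\Vert F^K-F_*\Vert+\Vert\partial_t(F^K-F_*)\Vert\le\epsilon'$ on $[0,T_1]$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L02}]
In the variable $1/(z-c(t))$, the closure of $\UU(t)$ in the Riemann sphere becomes a closed Jordan domain, near which $G=(z-c)^2F_*$ is holomorphic. Cover $[0,T_1]$ by finitely many intervals, on each of which these domains lie in the interior of one closed Jordan domain where $G$ is holomorphic. Fix a subordinate partition of unity. On each interval, approximate $G$ in $C^1$ by a Bernstein polynomial in $t$, and then approximate its finitely many coefficients by polynomials, using Runge's theorem. Summing and using Cauchy's estimates, we obtain an approximation of the required form, with some $M_1$ in place of $M_*$. Integration over $\partial\Omega_*(t)$ shows that $M_1-M_*$ is small in $C^1$, so we may replace $M_1$ by $M_*$.
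\end{proof}

\section{The boundary estimates}\label{sec04}

In the sequel, all curves, including $\partial\Omega_*(t)$, are parametrized conformally. Namely, $Z(t,\cdot)$ is the trace of the conformal map of the unit disk onto $\Omega(t)$ which sends $0$ to $c(t)$ and has a positive derivative there. Let $\BB(t)$ be the set of pairs $(Z,U)$ with
\[
 \Vert Z-Z_*(t)\Vert_{H^7}+\Vert U-U_*(t)\Vert_{H^7}<\epsilon_0 .
\]
We fix $\epsilon_0$ so small that these curves are uniformly embedded and lie within $r/2$ of $\partial\Omega_*(t)$. By a solution of \eqref{B1}--\eqref{B2} we mean one which stays in $\BB(t)$ and is Lipschitz in time with values in every Sobolev space, with $F$ holomorphic in $\UU(t)$ and Lipschitz in time. Denote
\[
 \XX_m=1+\Vert Z\Vert_{H^{m+7/2}}+\Vert U\Vert_{H^{m+2}} .
\]

\begin{Lemma}\label{L03}
Consider solutions with $\Vert F\Vert+\Vert\partial_tF\Vert\le M$.\\
(i) For every integer $m\ge5$, we have $\XX_m(t)\le C\XX_m(0)$, where $C$ depends on $m$ and $M$. Each Sobolev norm of $\partial_t(Z,U)$ is bounded in terms of $M$ and some $\XX_m(0)$.\\
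(ii) For two solutions, the quantity $\Delta=\Vert Z-\tilde Z\Vert_{H^{7/2}}+\Vert U-\tilde U\Vert_{H^2}$ satisfies
\[
 \Delta(t)^2\le C\Bigl(\Delta(0)^2+\Vert F-\tilde F\Vert^2(t)+\int_0^t\bigl(\Vert F-\tilde F\Vert^2+\Vert\partial_t(F-\tilde F)\Vert^2\bigr)\Bigr),
\]
where $C$ depends on $M$ and on finitely many Sobolev norms of the initial data.
\end{Lemma}

Following \cite{SZ1}, we use the curvature and its material derivative as the main unknowns. Let $H$ be the Hilbert transform on $\T$, so that $|\partial|=H\partial_\alpha$ is the multiplier $|k|$. Let $\Pi$ be the projection onto the negative frequencies. The commutator of $H$ or $\Pi$ with a function couples two frequencies $j$ and $k$ only if $jk\le0$, and then $|j|,|k|\le|j-k|$. By Young's inequality for convolutions,
\begin{equation}\label{COM}
 \Vert[H,f]h\Vert_{H^\nu}+\Vert[\Pi,f]h\Vert_{H^\nu}\les\Vert f\Vert_{H^{\nu+\nu'}}\Vert h\Vert_{H^{1-\nu'}},\qquad \nu,\nu'\ge0 .
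\end{equation}

\begin{proof}[Proof of Lemma~\ref{L03}]
We begin with several identities. Write
\[
 Z_\alpha=Je^{i\theta},\qquad\partial_s=J^{-1}\partial_\alpha,\qquad\NN=J^{-1}|\partial|,\qquad U_\alpha/Z_\alpha=q+iw .
\]
Since $Z$ is conformal,
\begin{equation}\label{E10}
 Z_\alpha=ie^{i\alpha}\exp\bigl((1+iH)\log J\bigr),\qquad\kappa=\theta_s=J^{-1}(1+|\partial|\log J).
\end{equation}
The function $(Z_t-\dot c)/Z_\alpha=(U-\dot c)/Z_\alpha-b$ extends holomorphically to the disk and has an imaginary mean. Therefore,
\begin{equation}\label{E11}
 b=\re\frac{U-\dot c}{Z_\alpha}+H\im\frac{U-\dot c}{Z_\alpha}.
\end{equation}
By \eqref{B2}, the function $G=\bar U-F(t,Z)$ has no negative frequencies, and so
\begin{equation}\label{E12}
 \Pi(q-iw)=[\Pi,\bar Z_\alpha^{-1}]\bar U_\alpha+\bar Z_\alpha^{-1}\,\Pi\,\partial_\alpha\bigl(F(t,Z)\bigr).
\end{equation}
By \eqref{B1}, we may write $D_tU=(-\sigma\kappa_s+ia)e^{i\theta}$ with $a$ real. Using $bZ_\alpha=U-Z_t$, we compute
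\[
 -\sigma\kappa_\alpha-iJa-U\bar U_\alpha-(\partial_tF)(t,Z)Z_\alpha=Z_\alpha G_t-Z_tG_\alpha .
\]
The right side has only positive frequencies, so its imaginary part is the Hilbert transform of its real part. Since $1-iH$ annihilates $G_\alpha$, we get $a=\sigma\NN\kappa+a_1$, where
\begin{equation}\label{E13}
 Ja_1=-\im\Bigl(-i[H,U]\bar U_\alpha+U(1-iH)\partial_\alpha\bigl(F(t,Z)\bigr)+(1-iH)\bigl((\partial_tF)(t,Z)Z_\alpha\bigr)\Bigr).
\end{equation}
Next, $D_tZ=U$ implies $D_t\theta=w$ and $[D_t,\partial_s]=-q\partial_s$, whence
\[
 D_t(q+iw)+(q+iw)^2=-\sigma\kappa_{ss}-a\kappa+i(a_s-\sigma\kappa\kappa_s).
\]
Set $\chi=D_t\kappa=w_s-q\kappa$. When we compute $D_t\chi$, the two terms containing $\kappa\kappa_{ss}$ cancel, and we obtain
\begin{equation}\label{E14}
 D_t\chi=\sigma\partial_s^2\NN\kappa+S,\qquad
 S=\partial_s^2a_1-\sigma\kappa_s^2+a\kappa^2-2(qw)_s-qw_s+\kappa(q^2-w^2)-q\chi .
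\end{equation}
Since $[\partial_s,\NN]=\partial_s[J^{-1},H]\partial_\alpha$, the functions $f=\partial_s^{m+1}\kappa$ and $h=\partial_s^m\chi$ solve
\begin{equation}\label{E15}
 D_tf=\partial_sh+r_1,\qquad D_th=\sigma\partial_s\NN f+r_2,
\end{equation}
with
\[
 r_1=-\sum_{j=0}^m\partial_s^j\bigl(q\,\partial_s^{m+1-j}\kappa\bigr),\qquad
 r_2=\sigma\sum_{j=0}^m\partial_s^{m+2-j}[J^{-1},H]\partial_\alpha\partial_s^j\kappa+\partial_s^mS+[D_t,\partial_s^m]\chi .
\]

For any solution of \eqref{E15}, the energy $\QQ=\sigma\int f|\partial|f\,d\alpha+\int h^2J\,d\alpha$ satisfies
\begin{equation}\label{E16}
 \frac{d\QQ}{dt}\les\Vert f\Vert_{H^{1/2}}^2+\Vert h\Vert_{L^2}^2+\Vert r_1\Vert_{H^{1/2}}^2+\Vert r_2\Vert_{L^2}^2 .
\end{equation}
Indeed, the leading terms add up to $2\sigma\int\partial_s(h\NN f)J\,d\alpha=0$. Transport contributes $\int qh^2J$ and $\sigma\int f_\alpha[H,b]f_\alpha$. The latter is $O(\Vert b\Vert_{H^2}\Vert f\Vert_{H^{1/2}}^2)$, since $|jk|^{1/2}\le|j-k|$ when $jk\le0$.

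(i) We use the tame product and composition estimates, the low norms being controlled by the definition of $\BB(t)$. From \eqref{COM}--\eqref{E11}, \eqref{E13}, and \eqref{E14}, we get
\begin{equation}\label{E17}
\begin{split}
 &\Vert J^{\pm1}\Vert_{H^{m+5/2}}+\Vert\kappa\Vert_{H^{m+3/2}}+\Vert(b,a_1)\Vert_{H^{m+2}}\\
 &\qquad+\Vert(q,w)\Vert_{H^{m+1}}+\Vert a\Vert_{H^{m+1/2}}+\Vert(\chi,S)\Vert_{H^m}\les\XX_m .
\end{split}
\end{equation}
By \eqref{COM} with $\nu'=1/2$ and interpolation,
\[
 \Vert[J^{-1},H]\partial_\alpha\partial_s^j\kappa\Vert_{H^{m+2-j}}\les\Vert J^{-1}\Vert_{H^{m+5/2-j}}\Vert\partial_s^j\kappa\Vert_{H^{3/2}}\les\XX_m .
\]
Hence $\Vert r_1\Vert_{H^{1/2}}+\Vert r_2\Vert_{L^2}\les\XX_m$, and \eqref{E16} gives $d\QQ/dt\les\XX_m^2$.

Conversely, $f-J^{-m-2}\partial_\alpha^{m+1}|\partial|\log J$ in $H^{1/2}$ and $h-J^{-m-1}\partial_\alpha^{m+1}w$ in $L^2$ are both $O(\XX_{m-1})$. So is the right side of \eqref{E12} in $H^{m+1}$. As $q$ is real, this gives $\Vert q\Vert_{H^{m+1}}\les\Vert w\Vert_{H^{m+1}}+\XX_{m-1}$. Using \eqref{E10} and $U_\alpha=(q+iw)Z_\alpha$, we conclude that $\XX_m\les\QQ^{1/2}+\XX_{m-1}$. By interpolation, $1+\QQ$ is thus comparable to $\XX_m^2$, and the Gronwall lemma applies. The bounds on the time derivatives follow from $Z_t=U-bZ_\alpha$ and $U_t=D_tU-bU_\alpha$.

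(ii) By (i), both solutions are bounded in high Sobolev norms. Denote differences by $\delta$, and let $\mathcal G=\Vert\delta F\Vert+\Vert\partial_t\delta F\Vert$. Subtracting the same formulas as above, we see that the left side of \eqref{E17} with $m=0$, evaluated on the differences, is $O(\Delta+\mathcal G)$. The only term in which \eqref{COM} is needed here is $[H,U]\bar U_\alpha$ in \eqref{E13}. It contributes $[H,\delta U]\bar U_\alpha$ and $[H,\tilde U]\delta\bar U_\alpha$, both of which are $O(\Delta)$ in $H^2$.

The pair $f=\delta(\kappa_s)$, $h=\delta\chi$ solves \eqref{E15} with the coefficients of the first solution. The new remainders contain the differences of the old ones, together with terms in which $\delta b$, $\delta J$, or $\partial_\alpha\delta J$ multiplies a smooth function. Therefore, $\Vert r_1\Vert_{H^{1/2}}+\Vert r_2\Vert_{L^2}\les\Delta+\mathcal G$. Also, $\Vert\partial_t\delta(Z,U)\Vert_{L^2}\les\Delta+\mathcal G$. As in (i), the identities \eqref{E10} and \eqref{E12} give
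\[
 \Delta\les\QQ^{1/2}+\Vert\delta Z\Vert_{H^{5/2}}+\Vert\delta U\Vert_{H^1}+\Vert\delta F\Vert,
\]
and by interpolation we may replace the two middle norms by $L^2$ norms. The Gronwall lemma for $\QQ+\Vert\delta(Z,U)\Vert_{L^2}^2$ completes the proof.
\end{proof}

\begin{Lemma}\label{L04}
Consider a solution of \eqref{PV}, or a smooth Euler solution with total vorticity zero. Assume that $(Z,U)\in\BB(t)$ and that the vorticity is supported in $B(c(t),2r)$. Then $\Vert F\Vert+\Vert\partial_tF\Vert$ is bounded in terms of $\sum|\Gamma_l|$, respectively $\Vert\omega(0)\Vert_{L^1}$. An Euler solution does not break down while these assumptions hold.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L04}]
For $z\in\UU(t)$, apply \eqref{W} to the real and imaginary parts of $\phi(z')=1/(z-z')$, and bound $g$ by \eqref{E8}. This gives the first claim. By Lemma~\ref{L03}(i), the boundary and $g$ are then bounded in every $C^k$. The vorticity solves the planar vorticity equation with the additional smooth, divergence-free field $\bar g$. It is therefore bounded in every $C^k$ by the classical two-dimensional estimates \cite{MB}, and the local theory continues the solution.
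\end{proof}

\section{Coupling with ordinary differential equations}\label{sec05}

We need to solve \eqref{B1}--\eqref{B2} together with
\begin{equation}\label{ODE}
 F=\frac1{2\pi i}\sum_l\frac{\Gamma_l}{z-z_l(t,y)},\qquad\dot y=\mathcal Y(t,y,Z,U),
\end{equation}
where $(t,y)$ belongs to an open set $\mathcal O$ of a Euclidean space. Here $\sum\Gamma_l=0$, and the functions $z_l$ are smooth with values in $B(c(t),r)$. We assume that $\mathcal Y$ is continuous and that it is Lipschitz in $(y,Z,U)$ for the norm $|y|+\Vert Z\Vert_{H^{7/2}}+\Vert U\Vert_{H^2}$, uniformly for $(Z,U)\in\BB(t)$ and $(t,y)$ in compact subsets of $\mathcal O$. By \eqref{E8}, the system \eqref{PV} is of this type.

\begin{Lemma}\label{L05}
For smooth data in $\BB(0)$ satisfying \eqref{B2}, the system \eqref{B1}, \eqref{B2}, \eqref{ODE} has a unique solution. It continues until $(Z,U)$ reaches the boundary of $\BB(t)$ or $(t,y)$ leaves every compact subset of $\mathcal O$. It depends continuously on the data in the $C^\infty$ topology.
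\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L05}]
For two solutions we have $\Vert\delta F\Vert\les|\delta y|$ and $\Vert\partial_t\delta F\Vert+|\delta\dot y|\les|\delta y|+\Delta$. Uniqueness and continuous dependence thus follow from Lemma~\ref{L03} and interpolation.

For existence we use a time step $h$. Given the state at the time $nh$, replace each point vortex by a smooth radial one of radius $r/2$. This does not change $F$ in $\UU(nh)$. Keeping $g$, we obtain smooth data for \eqref{E1}--\eqref{E4}. For small $h$, the vorticity stays in $B(c(t),2r)$ until the time $(n+1)h$, and Lemma~\ref{L04} applies. Let $(Z,U,F)$ be the state reached at that time. Update $y$ by the explicit Euler scheme, and let $F^+$ be the field given by \eqref{ODE}. Then $\Vert F^+-F\Vert\les h$. Replace $\bar U$ by
\[
 \bar U+\frac{2i}{Z_\alpha}\im\Pi\bigl((F^+-F)(Z)Z_\alpha\bigr).
\]
Since $\oint(F^+-F)\,dz=0$, the new function satisfies \eqref{B2} with $F^+$. The correction does not change $U\cdot Z_\alpha$, and its $H^{m+2}$ norm is $O(h\XX_m)$. Hence the energy $1+\QQ$ from the proof of Lemma~\ref{L03}(i) grows by a factor of at most $1+Ch$ in each step.

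Consequently, the approximations are bounded in every Sobolev norm and are Lipschitz in time up to jumps of size $O(h)$. This holds uniformly in $h$, as long as they stay in $\BB(t)$ and in a compact subset of $\mathcal O$. They satisfy $D_tZ=U$ and \eqref{B3} across the jumps. A subsequence converges to a solution, and the same bounds give the continuation statement.
\end{proof}

\section{A wheel of vortices}\label{sec06}

For an odd integer $n\geq3$, the \emph{wheel} is the configuration consisting of $0$ and the $n$-th roots of unity. No three of its points are collinear.

\begin{Lemma}\label{L06}
For every $k$ and $\epsilon_2>0$, there is an odd $n$ such that the following holds for all sufficiently small $\rho>0$. There exist a number $\gamma>0$, circulations $\Gamma_0,\dots,\Gamma_n$ with $0<|\Gamma_j|\le\gamma$ and $\sum\Gamma_j=0$, smooth functions $\Lambda_{jk}(t)$, and a solution of \eqref{B1}, \eqref{B2}, and \eqref{E5} on $[0,T_1]$ with $F=\frac1{2\pi i}\sum\Gamma_j/(z-x_j)$, such that
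\begin{equation}\label{E18}
 \Vert Z-Z_*\Vert_{H^k}+\Vert U-U_*\Vert_{H^k}\le\epsilon_2 .
\end{equation}
Moreover, the points $(x_j(t)-c(t))/\rho$ are within $O(\rho)$ of a rotation of the wheel.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L06}]
Take $F^K$ from Lemma~\ref{L02}, with $\epsilon'$ to be chosen, and put $M_k=0$ for $K<k<n$, where
\[
 n=2K+7,\qquad\Gamma=\rho^{-K-1},\qquad\gamma^2=\Gamma^2/\rho,\qquad\Gamma_0=-n\Gamma,\qquad\Gamma_1=\dots=\Gamma_n=\Gamma .
\]
The constants $C_K$ and those in the symbols $O(\cdot)$ may depend on $F^K$ but not on $\rho$. The constants $C$ depend on neither.

\textbf{The positions.} The map
\[
 \C^n\ni\mathsf y\mapsto\Bigl(\sum|\mathsf y_j|^2-n,\ \sum\mathsf y_j,\ \dots,\ \sum\mathsf y_j^{n-1}\Bigr)\in\R\times\C^{n-1}
\]
vanishes at $\mathsf y^0=(e^{2\pi ij/n})_{j=1}^n$ and is a submersion there. Indeed, the last $n-1$ components have a surjective differential by Vandermonde's determinant, while the direction $\mathsf y^0$ changes only the first component. Let $Y(P_0,\dots,P_{n-1})$ be a smooth local right inverse with $Y(0)=\mathsf y^0$. Given $y=(M_1,I,\varphi)\in\C\times\R\times\R$, we set
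\begin{equation}\label{E19}
 x_0=c,\qquad x_j=c+\rho e^{i\varphi}Y_j(P),\qquad
 P_0=\frac{I-2c\cdot M_1}{\Gamma\rho^2},\qquad P_k=\frac{M_ke^{-ik\varphi}}{\Gamma\rho^k}.
\end{equation}
For bounded $M_1$ and $I$, we have $P=O(\rho)$. By construction,
\begin{equation}\label{E20}
 \sum_j\Gamma_j(x_j-c)^k=M_k\quad(1\le k<n),\qquad\sum_j\Gamma_j|x_j|^2=n\Gamma\rho^2+I .
\end{equation}

\textbf{The equations.} We impose
\begin{equation}\label{E21}
 \dot M_1=\frac12\oint U^2\,d\bar Z,\qquad\dot I=\re\oint Z\bar U^2\,dZ .
\end{equation}
Since $\bar U=F+g$ and $F=O(z^{-2})$, the residue theorem shows that the right sides equal $\sum\Gamma_j\overline{g(x_j)}$ and $2\re\sum\Gamma_jx_jg(x_j)$. Hence the quantities
\[
 f_j=-2\pi i\,\Gamma_j\bigl(\dot x_j-\overline{g(x_j)}\bigr)-\sum_{k\ne j}\frac{\Gamma_j\Gamma_k}{\bar x_j-\bar x_k}
\]
satisfy
\begin{equation}\label{E22}
 \sum f_j=0,\qquad\im\sum\bar x_jf_j=0 .
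\end{equation}
The third equation is
\begin{equation}\label{E23}
 \re\sum(\bar x_j-\bar c)f_j=\gamma^2 .
\end{equation}
By \eqref{E19} and \eqref{E21}, its left side has the form $2\pi\Gamma\rho^2(n+O(\rho))\dot\varphi+O(\Gamma^2)$. It thus determines
\begin{equation}\label{E24}
 \dot\varphi=\frac{\gamma^2}{2\pi n\Gamma\rho^2}\bigl(1+O(\rho)\bigr).
\end{equation}
We have obtained a system of the type \eqref{ODE}. We solve it by Lemma~\ref{L05}, with the data
\[
 y(0)=(M_*(0),0,0),\qquad Z(0)=Z_*(0),\qquad\bar U(0)=\bar U_*(0)+(F-F_*)(0,Z(0)).
\]

\textbf{The approximation.} While $(Z,U)\in\BB(t)$, the functions $M_1$, $I$, and their derivatives are bounded by $C$. Expanding $F$ in powers of $1/(z-c)$ and using \eqref{E20}, we get
\[
 F=F^K+\frac{M_1-M_*}{2\pi i(z-c)^2}+F^{\rm rem},
\]
where $F^{\rm rem}$ contains the moments of order at least $n$. By \eqref{E24}, we have $|\dot x_j-\dot c|\le C_K\gamma^2/(\Gamma\rho)$, whence
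\[
 \Vert F^{\rm rem}\Vert+\Vert\partial_tF^{\rm rem}\Vert\le C_K\gamma^2\rho^{n-2}\le C_K\rho .
\]
Take $\rho$ so small that $C_K\rho\le\epsilon'\le1$. Then Lemma~\ref{L03} applies with constants independent of $K$ and $\rho$. Let $\Delta$ be the distance to $(Z_*,U_*)$ as in that lemma. By Lemma~\ref{L01}(iii), we have $|\dot M_1-\dot M_*|\le C\Delta$, and therefore
\[
 \Vert F-F_*\Vert\le C\Bigl(\epsilon'+\int_0^t\Delta\Bigr),\qquad
 \Vert\partial_t(F-F_*)\Vert\le C\Bigl(\epsilon'+\Delta+\int_0^t\Delta\Bigr).
\]
Lemma~\ref{L03}(ii) and the Gronwall lemma give $\Delta\le C\epsilon'$. We interpolate this with the bounds of Lemma~\ref{L03}(i). For small $\epsilon'$, the solution then stays away from the boundary of $\BB(t)$, exists on $[0,T_1]$, and satisfies \eqref{E18}. By the equations, it is smooth in time.

\textbf{The positivity.} The equation \eqref{E5} is equivalent to
\begin{equation}\label{E25}
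 \sum_{k\ne j}\Lambda_{jk}\frac{x_j-x_k}{|x_j-x_k|^2}=f_j,\qquad j=0,\dots,n .
\end{equation}
The orthogonal complement of the range of the left side, as a linear function of $\Lambda$, consists of the vectors $(v_j)$ with $(v_j-v_k)\cdot(x_j-x_k)=0$ for all $j$ and $k$. Since the points are not collinear, these are the infinitesimal rigid motions. Thus the rank is constant, and \eqref{E25} is solvable by \eqref{E22}. By \eqref{E23}, every solution satisfies $\sum_{j<k}\Lambda_{jk}=\gamma^2$.

From \eqref{E19} and \eqref{E24}, we obtain
\[
 \frac{\rho e^{-i\varphi}}{\gamma^2}f_j=\frac{\mathsf y^0_j}n+O(\rho),\qquad\text{where }\mathsf y_0^0=0 .
\]
On the exact wheel we have $\sum_{k\ne j}1/(\bar{\mathsf y}^0_j-\bar{\mathsf y}^0_k)=\frac{n+1}2\mathsf y^0_j$. Hence the constant vector with the entries $2\gamma^2/(n(n+1))$ solves \eqref{E25} up to a relative error $O(\rho)$. The exact solution closest to it depends smoothly on $t$, and it is positive when $\rho$ is small.
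\end{proof}

\section{The scattering of a pair}\label{sec07}

Consider three point vortices in the plane. Two of them are at $z_\pm=m\pm d/2$ and have the circulations $\pm\gamma$, and the third is at $x$ and has the circulation $\mu\gamma$. In the absence of the third one, the pair moves with the speed $\gamma/(2\pi|d|)$ in the direction
\[
 e=-id/|d| .
\]
Introduce the variable $\zeta=\xi+i\eta=(x-m)/d$. The third vortex is ahead of the pair when $\eta<0$ and behind it when $\eta>0$. With the new time $ds=\gamma\,dt/(2\pi|d|^2)$, a direct computation gives
\begin{equation}\label{S1}
 \zeta'=i\Bigl(1+\frac{1+2\mu\xi}{\bar\zeta^2-1/4}\Bigr),\qquad\frac{d'}d=-\frac{i\mu}{\bar\zeta^2-1/4}.
\end{equation}
The next lemma shows that the angle of deflection is unbounded. This is due to the rotating equilateral triangle at $\zeta=-i\sqrt3/2$.

\begin{Lemma}\label{L07}
Let $0<|\mu|\le1$. There is $C_0$ such that the following holds for all sufficiently large $R$. Every solution of \eqref{S1} with the data
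\[
 \xi\sgn\mu=\xi_0\in(0,1],\qquad-\eta\in[R/2,2R]
\]
stays away from $\pm1/2$, satisfies $|\xi|\le C_0$, and reaches the line $\eta=R$ transversally in finite time. The change $\Theta$ of $\arg d$ up to that time is a continuous function of the data, and $\Theta\sgn\mu\to\infty$ as $\xi_0\to0$, uniformly in the initial value of $\eta$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L07}]
Using the symmetry $(\zeta,\mu,d)\mapsto(-\bar\zeta,-\mu,\bar d)$, we may assume that $\mu>0$. With $Q=\zeta^2-1/4$, we have
\begin{equation}\label{S2}
 \xi'=-\frac{2\xi\eta(1+2\mu\xi)}{|Q|^2},\qquad\eta'=1+(1+2\mu\xi)\re\frac1Q,\qquad(\arg d)'=\mu\,\frac{1-\eta'}{1+2\mu\xi}.
\end{equation}
Thus $\xi$ remains positive, and the function
\[
 \Psi=(1+2\mu\xi)\Bigl|\frac{\zeta-1/2}{\zeta+1/2}\Bigr|^{2\mu}=(1+2\mu\xi)\Bigl(1-\frac{2\xi}{(\xi+1/2)^2+\eta^2}\Bigr)^\mu
\]
is conserved. For $R$ large, the data satisfy $1<\Psi\le1+2\mu$. Since $\Psi\to0$ as $\zeta\to1/2$ and $\Psi\to\infty$ as $\xi\to\infty$, the orbit stays away from $1/2$ and $\xi\le C_0$. Increasing $R$, we have $\eta'\ge1/2$ whenever $|\eta|\ge R/2$.

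If $\eta=0$ and $0<\xi<1/2$, then $\Psi\le e^{2\mu\xi}e^{-8\mu\xi}<1$. Hence the orbit can meet $\eta=0$ only where $\xi>1/2$, and there $\eta'>0$. It follows that $\eta$ changes its sign at most once, and so $\xi$ has at most two intervals of monotonicity. If the orbit were bounded, then $\xi$ would be a positive constant on its limit set, because $\Psi>1$. By \eqref{S2}, this invariant set would lie in $\{\eta=0\}$, which contradicts $\eta'>0$. Thus the orbit reaches $\eta=R$ at some time $s_*$, transversally, and $s_*$ and $\Theta$ are continuous.

On $[0,s_*]$, we have $|\eta|\le2R$, and the total variation of $\xi$ is at most $2C_0$. Integrating the last equation in \eqref{S2} by parts gives
\[
 \Theta\ge\frac{\mu s_*}{1+2\mu C_0}-C(R).
\]
On the invariant line $\xi=0$, the equation is $\eta'=1-(\eta^2+1/4)^{-1}$, so the orbits coming from below never pass $\eta=-\sqrt3/2$. By continuous dependence, $s_*\to\infty$ uniformly as $\xi_0\to0$.
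\end{proof}

\section{The pair as a control}\label{sec08}

We fix a solution given by Lemma~\ref{L06} with $k\ge7$, $\epsilon_2\le\epsilon_0/2$, and $\rho<r/4$ small, and we mark it with the superscript $\circ$. In this section, all constants may depend on it.

\begin{Lemma}\label{L08}
For every sufficiently small $\ell>0$, there is a solution of the point vortex system \eqref{B1}, \eqref{B2}, \eqref{PV} on $[0,T]$, with the vortices $x_0,\dots,x_n,z_+,z_-$ of circulations $\Gamma_0,\dots,\Gamma_n,\gamma,-\gamma$, all of which stay in $B(c(t),4\rho)$. As $\ell\to0$, we have $(Z,U)\to(Z^\circ,U^\circ)$ in every Sobolev norm, uniformly on $[0,T]$.
\end{Lemma}

We keep the notation $m$, $d$, $e$ for the pair and write
\[
 \zeta_j=\frac{x_j-m}d,\qquad L_{jk}=|x_k-x_j|,\qquad e_{jk}=\frac{x_k-x_j}{L_{jk}},\qquad\mu_j=\frac{\Gamma_j}\gamma .
\]
A solution is called \emph{$\epsilon_1$-close} on a time interval if its vortices are in $B(c(t),4\rho)$ and
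\[
 \Vert Z-Z^\circ\Vert_{H^7}+\Vert U-U^\circ\Vert_{H^7}+\max_j|x_j-x_j^\circ|\le\epsilon_1
\]
there. We fix $\epsilon_1<\epsilon_0/2$ so small that each segment $[x_j,x_k]$ stays at a fixed distance from the other points $x_{j'}$, and that each angle between two such segments is within $1/4$ of its value on the wheel.

The initial data will be bounded in every Sobolev norm. By Lemmas~\ref{L03}(i) and~\ref{L04}, the functions $Z$, $U$, and $g$ of an $\epsilon_1$-close solution are then bounded and Lipschitz in time in every $C^k$, uniformly in $\ell$.

The size of the pair is controlled by the quantity $E=\sum_{l<l'}\Gamma_l\Gamma_{l'}\log|z_l-z_{l'}|$, where the sum is over all $n+3$ vortices. It is conserved by \eqref{PV} when $g=0$, and in general
\begin{equation}\label{P1}
 \dot E=\sum_{l<l'}\Gamma_l\Gamma_{l'}\mathcal G(z_l,z_{l'}),\qquad
 \mathcal G(z,z')=\frac{\bigl(\overline{g(z)}-\overline{g(z')}\bigr)\cdot(z-z')}{|z-z'|^2},
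\end{equation}
which is bounded. Define $\delta(t)$ by
\begin{equation}\label{P2}
 \gamma^2\log(\ell\delta)=\sum_{j<k}\Gamma_j\Gamma_k\log L_{jk}-E,\qquad\text{so that}\qquad
 |d|=\ell\delta\prod_j\Bigl|\frac{x_j-z_+}{x_j-z_-}\Bigr|^{\mu_j}.
\end{equation}
Our data will satisfy $\delta(0)=1+O(\ell)$. Hence $1/C\le\delta\le C$ for $\epsilon_1$-close solutions.

We choose below a small angle $\vartheta$, then a large number $R$, and finally $\ell$. The pair \emph{departs from $x_j$} if $\im\zeta_j=R$ and $|\re\zeta_j|\le2C_0$, where $C_0$ is the larger of the two constants given by Lemma~\ref{L07} for $\mu_0$ and $\mu_1$. By \eqref{P2}, we then have $\ell/C\le|d|\le C\ell$, with $C$ independent of $R$.

Consider a continuous family of solutions indexed by a compact interval, along with a time $t_0$ which depends continuously on the index. We say that the family is \emph{aimed from $x_j$ at $x_k$} at the time $t_0$ if the pair departs from $x_j$ at that time and the angle from $e_{jk}$ to $e$ lies in $[-\vartheta,\vartheta]$, attaining both extreme values in the family.

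\begin{Lemma}\label{L09}
Assume that a family is $\epsilon_1/2$-close on $[0,t_0]$, where $t_0\le T$, and is aimed from $x_j$ at $x_k$ at the time $t_0$. Let $k'\ne k$. If $\ell$ is small, then on some compact subinterval the solutions exist and are $\epsilon_1$-close up to a time $t_1$ at which they are aimed from $x_k$ at $x_{k'}$. On this subinterval, for any Lipschitz function $\Phi$,
\begin{equation}\label{P3}
 \int_{t_0}^{t_1}\Phi(m,e)\,dt=\frac{2\pi}\gamma\,\ell\,\delta\,L_{jk}\Bigl(\int_0^1\Phi\bigl(x_j+s(x_k-x_j),e_{jk}\bigr)\,ds+o(1)\Bigr),
\end{equation}
where the right side is evaluated at $t_0$. The error $o(1)$ tends to zero with $\ell$, uniformly in the solution and in $\Phi$ from a bounded set of Lipschitz functions. Also, $|d|\le C(R)\ell$ on $[t_0,t_1]$.
\end{Lemma}

We refer to $[t_0,t_1]$ as a \emph{trip} from $x_j$ to $x_k$.

\begin{proof}[Proof of Lemma~\ref{L09}]
\textbf{The flight.} Let $d_0$, $e_0$, $\mathbf e$, and $L$ be the values of $d$, $e$, $e_{jk}$, and $L_{jk}$ at $t_0$, and put
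\[
 v_0=\frac\gamma{2\pi|d_0|},\qquad\varpi(t)=\min\{|m-x_j|,|m-x_k|\}.
\]
We follow the solution until the first time $t'$ at which $(x_k-m)\cdot\mathbf e=R|d_0|$. Suppose that, up to some time before $t'$, we have $|d/d_0-1|\le\vartheta/10$ and $\varpi\ge R|d_0|/4$, while the pair keeps a fixed distance from the other vortices. Then \eqref{PV} gives
\begin{equation}\label{P4}
 \Bigl|\dot m-\frac{\gamma e}{2\pi|d|}\Bigr|+|\dot x_j|+|\dot x_k|\le\frac C\varpi\le\frac{Cv_0}R,\qquad\frac{|\dot d|}{|d|}\le\frac C{\varpi^2},
\end{equation}
with $C$ independent of $\vartheta$ and $R$. For $R$ large, the velocities of $m-x_j$ and $m-x_k$ are thus within $\vartheta v_0/4$ of $v_0e_0$.

It follows that $(m-x_j)\cdot\mathbf e$ increases at a rate of at least $v_0/2$, starting above $R|d_0|/2$, and that $(x_k-m)\cdot\mathbf e$ decreases at a rate of at least $v_0/2$ toward $R|d_0|$. Therefore,
\[
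 \varpi\ge\frac{R|d_0|}2,\qquad\int\frac{dt}{\varpi^2}\le\frac C{v_0R|d_0|}\le\frac CR,\qquad\int\frac{dt}\varpi\le C\ell|\log\ell| .
\]
Moreover, the pair stays within $C\vartheta$ of the segment $[x_j,x_k]$. If $\vartheta$ is small and $R$ is large, these bounds improve our assumptions. The state $(Z,U,x)$ changes by $o(1)$, so by Lemma~\ref{L05} the solution exists up to $t'=t_0+O(\ell)$. The time $t'$ depends continuously on the index, by transversality.

When $e_0=e^{\pm i\vartheta}\mathbf e$, the component of $(m-x_k)(t')$ along $i\mathbf e$ has the sign $\pm$ and is at least $L\vartheta/2$ in absolute value. The component along $\mathbf e$ is $O(R\ell)$. Hence $\re\zeta_k(t')$ attains both positive and negative values of order $1/\ell$.

By Lemma~\ref{L07}, we may choose $\xi_1\in(0,1)$ such that $\Theta\sgn\mu_k$ for any data with $\xi_0=\xi_1$ exceeds its value for any data with $\xi_0=1$ by more than $10\pi$. By the intermediate value theorem, there is a subinterval on which $\sgn(\mu_k)\re\zeta_k(t')$ lies in $[\xi_1,1]$ and attains both endpoints. On it, $-\im\zeta_k(t')\in[R/2,2R]$, by the definition of $t'$.

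\textbf{The encounter.} Near $x_k$, the other vortices and $g$ induce velocities of order one. Hence $\zeta_k$ and $\log d$ satisfy \eqref{S1}, with $\mu=\mu_k$, up to errors $O(\ell)$. The data lie in a compact subset of those allowed in Lemma~\ref{L07}. By continuous dependence, the pair departs from $x_k$ at a time $t_1=t'+O(\ell^2)$, which is continuous in the index. During the encounter, $|d|$ is comparable to $\ell$, the state $(Z,U,x)$ changes by $O(\ell)$, and $\arg d$ changes by $\Theta+o(1)$.

At the time $t'$, the angle between $e$ and $e_{jk}$ is at most $2\vartheta$. The angle between $e_{jk}$ and $e_{kk'}$ varies by at most $1/2$ in the family. Hence a continuous determination of the angle from $e_{kk'}$ to $e$ at the time $t_1$ ranges over an interval of length greater than $4\pi$. On a further subinterval, it ranges exactly over $[-\vartheta,\vartheta]$ modulo $2\pi$, and the family is aimed from $x_k$ at $x_{k'}$.

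\textbf{The time averages.} Fix a small $\varpi_0>0$. The encounter and the part of the flight where $\varpi<\varpi_0$ take a total time $O(\varpi_0\ell+\ell^2)$. On the rest of the flight, \eqref{P4} shows that the relative changes of $d$ and $\dot m$ are $O(\ell/\varpi_0)$. By \eqref{P2}, we also have $|d|=\ell\delta(t_0)(1+o(1))$ there. Thus, up to $o(1)$, the pair moves along a straight line with the speed $\gamma/(2\pi\ell\delta)$, from a point within $C\varpi_0$ of $x_j$ to a point within $C\varpi_0$ of $x_k$. Letting $\ell\to0$ and then $\varpi_0\to0$, we obtain \eqref{P3}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L08}]
The order of the visits has to be the same for all members of a family. We therefore prescribe it in terms of the number of trips and not in terms of $t$.

\textbf{The averaged system.} Let $\nu_{jk}=\nu_{kj}$ be smooth positive functions on $\R$ with $\sum_{j<k}\nu_{jk}=1$. We consider \eqref{B1}, \eqref{B2}, and \eqref{E5}, together with the equations
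\begin{align}
 &\frac d{dt}\Bigl(\sum_{j<k}\Gamma_j\Gamma_k\log L_{jk}-\gamma^2\log\delta\Bigr)=\sum_{j<k}(\Gamma_j\Gamma_k+\Lambda_{jk})\,\mathcal G(x_j,x_k),\label{P5}\\
 &\dot\tau=\frac{\gamma}{2\pi\delta\sum_{j<k}\nu_{jk}(\tau)L_{jk}},\qquad\Lambda_{jk}=2\pi\gamma\,\delta\,L_{jk}\,\nu_{jk}(\tau)\,\dot\tau\label{P6}
\end{align}
for two additional unknowns $\delta$ and $\tau$, where $\delta(0)=1$ and $\tau(0)=0$. This is a system of the type \eqref{ODE}, so its solution is unique.

We choose $\nu$ so that the fixed solution solves this system. Namely, we define $\delta^\circ$ by \eqref{P5} and then set
\[
 \dot\tau^\circ=\frac1{2\pi\gamma\delta^\circ}\sum_{j<k}\frac{\Lambda^\circ_{jk}}{L^\circ_{jk}},\qquad
 \nu_{jk}(\tau^\circ(t))=\frac{\Lambda^\circ_{jk}/L^\circ_{jk}}{\sum_{j'<k'}\Lambda^\circ_{j'k'}/L^\circ_{j'k'}},
\]
extending $\nu$ smoothly outside the range of $\tau^\circ$. Since $\sum\Lambda^\circ_{jk}=\gamma^2$, both equations in \eqref{P6} hold.

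\textbf{The itinerary.} For each $\ell$, choose a sequence $j_0,j_1,\dots$ in $\{0,\dots,n\}$ with $j_{i+1}\ne j_i$, such that
\begin{equation}\label{P7}
 \ell\,\#\bigl\{i\le\tau/\ell:\{j_i,j_{i+1}\}=\{j,k\}\bigr\}\to\int_0^\tau\nu_{jk}
\end{equation}
as $\ell\to0$, locally uniformly in $\tau$. For instance, divide the indices $i$ into blocks of length about $\ell^{-1/2}$. In each block, go back and forth along each edge $\{j,k\}$ for about $\nu_{jk}\ell^{-1/2}$ steps, using at most one extra step to pass to the next edge.

As the initial data, we take $Z^\circ(0)$, $x^\circ(0)$, the function $g^\circ(0)$, and the pair determined by
\[
 \zeta_{j_0}=iR,\qquad|d|=\ell,\qquad e=e^{i\vartheta'}e_{j_0j_1},\qquad\vartheta'\in[-\vartheta,\vartheta].
\]
We define $U(0)$ by \eqref{B2}, so that $U(0)=U^\circ(0)+O(\ell)$ in every Sobolev norm. By \eqref{P2}, we have $\delta(0)=1+O(\ell)$. This family, indexed by $\vartheta'$, is aimed from $x_{j_0}$ at $x_{j_1}$.

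\textbf{The limit.} Let $\ell\to0$ along a sequence. Suppose that we have solutions with these data which are $\epsilon_1$-close and consist of trips following the itinerary, up to the end $t^\ell\le T_1$ of some trip. We claim that their distance to $(Z^\circ,U^\circ,x^\circ)$ on $[0,t^\ell]$ tends to zero in every Sobolev norm.

On a short time interval, let $\phi$ be a smooth function which is affine in a neighborhood of each $x_j$, and apply \eqref{W}. The pair contributes $O(\ell)$ to $\sum\Gamma_l\phi(z_l)$ and to the term containing $g$. Its interaction with $x_j$ is also $O(\ell)$, because $\KK_\phi(\cdot,x_j)$ vanishes near $x_j$ and is therefore smooth. Since $d/|d|=ie$, the interaction of $z_+$ with $z_-$ equals
\begin{equation}\label{P8}
 -\gamma^2\KK_\phi(z_+,z_-)=\frac{\gamma^2}{2\pi}\nabla^2\phi(m)(ie,e)+O(\ell).
\end{equation}
In particular, the positions $x_j$ are uniformly Lipschitz up to errors $O(\ell)$. By \eqref{P1} and \eqref{P2}, so is $\delta$. Let $\tau(t)$ be $\ell$ times the number of trips completed by the time $t$. By \eqref{P3}, it has the same property.

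Along a subsequence, $t^\ell$ converges, and $(Z,U,x,\delta,\tau)$ converges uniformly, with $(Z,U)$ converging in every Sobolev norm. The field of the pair is $O(\ell)$ in $\UU(t)$. Hence the limit satisfies \eqref{B1}--\eqref{B2} with the field of the vortices $x_j$ alone.

By \eqref{P7} and \eqref{P3} with $\Phi=1$, the time spent on the trips between $x_j$ and $x_k$ converges to the measure
\[
 \frac{2\pi}\gamma\,\delta L_{jk}\,\nu_{jk}(\tau)\,d\tau .
\]
These measures add up to $dt$. This gives the first equation in \eqref{P6} and shows that each of them equals $\gamma^{-2}\Lambda_{jk}\,dt$, with $\Lambda_{jk}$ defined by the second.

The average of the main term in \eqref{P8} over the segment $[x_j,x_k]$, with $e=\pm e_{jk}$, is $\gamma^2\KK_\phi(x_j,x_k)$. By \eqref{P3}, the limit of \eqref{W} is therefore
\[
 \frac d{dt}\sum_j\Gamma_j\phi(x_j)=\sum_j\Gamma_j\nabla\phi(x_j)\cdot\overline{g(x_j)}+\sum_{j<k}(\Gamma_j\Gamma_k+\Lambda_{jk})\KK_\phi(x_j,x_k).
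\]
As the affine functions are arbitrary, this is \eqref{E5}.

We treat \eqref{P1} in the same way. The interaction of the pair with $x_j$ is bounded, and it is $O(\ell)$ when $m$ is at a fixed distance from $x_j$. It thus disappears in the limit. Since the field $\bar g$ is divergence-free, we have
\[
 -\gamma^2\mathcal G(z_+,z_-)=\gamma^2\,e\cdot(e\cdot\nabla)\bar g(m)+O(\ell),
\]
and the average of this term over $[x_j,x_k]$ is $\gamma^2\mathcal G(x_j,x_k)$. In view of \eqref{P2}, we obtain \eqref{P5}. Thus the limit solves the averaged system, and the claim follows by uniqueness.

\textbf{The induction.} By the claim, if $\ell$ is small, then every $\epsilon_1$-close solution which follows the itinerary up to the end of a trip is in fact $\epsilon_1/2$-close up to that time. We may therefore apply Lemma~\ref{L09} repeatedly, starting with the initial family, and obtain nested intervals of values of $\vartheta'$. Each trip takes a time between $\ell/C$ and $C\ell$. After finitely many steps, some member of the family is defined past the time $T$. It is the required solution, and its convergence follows from the claim.
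\end{proof}

\section{The concluding argument}\label{sec09}

It remains to replace the point vortices by smooth ones. The following lemma is a version of the localization theorem in \cite{MP}. We include a short proof, which uses higher moments as in \cite{ISG}.

\begin{Lemma}\label{L10}
Let $\omega$ be a smooth vorticity of one sign with a fixed integral $\Gamma\ne0$. Assume that it is transported by its own Biot--Savart field plus a divergence-free field $v$. Assume also that its support stays in a disk of fixed radius on which $v$ has a fixed Lipschitz constant. If $\omega(0)$ is supported in a disk of radius $h$ and $|\omega(0)|\le Ch^{-2}$, then the distance from the center $B(t)=\Gamma^{-1}\int z\omega$ to any point of the support tends to zero with $h$, uniformly on $[0,T]$.
\end{Lemma}

\begin{proof}[Proof of Lemma~\ref{L10}]
Let $I_j=\Gamma^{-1}\int|z-B|^j\omega$. Since $\dot B=\Gamma^{-1}\int v\omega$, we have $|v(z)-\dot B|\le C(|z-B|+I_1)$. The self-induced field does not contribute to $\dot I_2$, and so $\dot I_2\le CI_2$. Therefore, $I_1\le Ch$ and $I_2+I_3+I_5\le Ch^2$. In coordinates centered at $B$, the function $\phi=|z|^6$ satisfies
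\[
 |\KK_\phi(z,z')|\le C\bigl(|z|^3|z'|+|z||z'|^3\bigr),
\]
because $z\cdot i(z-z')=z'\cdot i(z-z')$ is at most $\min\{|z|,|z'|\}|z-z'|$ in absolute value. Hence $\dot I_6\le C(I_6+I_1I_5+I_1I_3)$, which gives $I_6\le Ch^3$.

Fix $\rho_0>0$, and consider a particle at $z$ with $|z|\ge\rho_0$. The vorticity in $\{|z'|\le|z|/2\}$ contributes at most $CI_1/\rho_0^2$ to its radial velocity. The remaining vorticity has a mass of at most $Ch^3\rho_0^{-6}$, so it induces a velocity of at most $C(h^3\rho_0^{-6}h^{-2})^{1/2}$. Thus $d|z|/dt\le C|z|+o(1)$ as $h\to0$, and the support stays within $e^{CT}(\rho_0+o(1))$ of $B$. Since $\rho_0$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T01}]
We choose $(Z_*,U_*,F_*)$ by Lemma~\ref{L01}, then a wheel by Lemma~\ref{L06}, with $4\rho<\epsilon/2$, and then $\ell$ by Lemma~\ref{L08}. We obtain a solution $(Z^\ell,U^\ell,z_l)$ of the point vortex system on $[0,T]$. Its vortices are in $B(c(t),4\rho)$, and $(Z^\ell,U^\ell)$ is as close to $(Z_*,U_*)$ as we wish in $H^{k+7}$. This solution is now fixed. Choose $r_1<\min\{\epsilon/2,r\}$ so that its vortices are always at least $4r_1$ apart.

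At the initial time, replace each point vortex by a smooth radial vorticity of one sign, which has the same circulation, is supported in a disk of radius $h$, and is bounded by $Ch^{-2}$. Keep the domain and $g$. This defines a smooth divergence-free velocity with the same boundary values. Let $(Z^h,U^h)$ correspond to the resulting solution of \eqref{E1}--\eqref{E4}. Let $T_h\le T$ be the largest time up to which $(Z^h,U^h)\in\BB(t)$ and the $l$-th vortex is supported in $B(z_l(t),r_1)$ for all $l$. By Lemma~\ref{L04}, the solution is smooth on $[0,T_h]$. By Lemma~\ref{L03}(i), the functions $(Z^h,U^h)$ are bounded and Lipschitz in time in every Sobolev norm, uniformly in $h$.

On $[0,T_h]$, each vortex is moved by its own field and by a uniformly Lipschitz field, which is the sum of $\bar g$ and the fields of the other vortices. By Lemma~\ref{L10}, the supports shrink to their centers as $h\to0$. The centers therefore satisfy \eqref{PV} up to errors $o(1)$. Every subsequential limit of the centers and of $(Z^h,U^h)$ solves the point vortex system with the data of $(Z^\ell,U^\ell,z_l)$. By Lemma~\ref{L05}, it coincides with that solution. Consequently, the conditions defining $T_h$ hold with a margin for small $h$. Thus $T_h=T$, and $Z^h\to Z^\ell$ in every Sobolev norm, uniformly on $[0,T]$.

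For small $h$, the vorticity is supported in $B(c(t),\epsilon)$, and $Z^h$ is as close to $Z_*$ as we wish in $C^k$. The parametrization in Lemma~\ref{L01}(i) has the form $Z_*(t,\psi(t,\alpha))$ for a fixed smooth family $\psi(t,\cdot)$ of diffeomorphisms of $\T$. Then $\tilde X(t,\alpha)=Z^h(t,\psi(t,\alpha))$ satisfies \eqref{E6}.
\end{proof}

\section{Consequences and the case of zero surface tension}\label{sec10}

\begin{Corollary}\label{C01}
Let $\sigma,T,\epsilon>0$ and $k\in\mathbb N$, and let $\Omega_0$ and $\Omega_1$ be smooth, bounded, simply connected domains of the same area.\\
(i) There is a smooth solution of \eqref{E1}--\eqref{E4} whose boundary stays within $\epsilon$ of $\partial\Omega_0$ in $C^k$ on the whole interval $[0,T]$.\\
(ii) There is a smooth solution on $[0,T]$ whose boundary is within $\epsilon$ of $\partial\Omega_0$ in $C^k$ at the time $0$ and within $\epsilon$ of $\partial\Omega_1$ at the time $T$.
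\end{Corollary}

\begin{proof}[Proof of Corollary~\ref{C01}]
For (i), apply Theorem~\ref{T01} to a constant motion. For (ii), the Riemann mapping theorem gives smooth deformations of both domains into a disk, and hence a motion joining them. A time-dependent dilation and translation make it admissible without changing its endpoints.
\end{proof}

If $(\Omega,u,p)$ solves \eqref{E1}--\eqref{E4}, then $(\Omega\times\T,(u,0),p)$ solves the three-dimensional problem with surface tension. The theorem thus applies also to liquid columns which are invariant along their axis. We do not know whether it holds for a bounded drop in $\R^3$.

Finally, the assumption $\sigma>0$ is essential. Let $\sigma=0$, and consider a smooth solution satisfying the Rayleigh--Taylor condition $\partial_Np<0$, which is the standard hypothesis for well-posedness in this case \cite{IPTT}. For a unit vector $e$, let
\[
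 h_e(t)=\max_{z\in\partial\Omega(t)}z\cdot e .
\]
A particle $Z(t)$ attaining the maximum at a time $t_0$ is at a point where $N=e$, so that $\ddot Z(t_0)\cdot e=-\partial_Np>0$. Hence $h_e$ is touched from below at every time by a function with a positive second derivative, and it is therefore convex. Convexity is preserved under uniform limits. An ellipse of constant area with oscillating axes is thus not a limit of such solutions, although it is a limit of smooth solutions for every $\sigma>0$.

\end{document}
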